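# Gapless Phase of the Easy-Plane Spin Rotator Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin rotator chain is a spin-1/2 chain with one dangling spin per site, so that each rung carries the dynamical symmetry $SO(4)$. With XY exchange along the leg it is Doniach's Kondo necklace, which is generally believed to be gapped at every nonzero rung exchange. We prove that it is gapless at all sufficiently weak rung exchanges of either sign. A ring of $L$ rungs has an excitation of energy $O(1/L)$, and the magnetization of a segment has a variance that grows at least logarithmically with its length. The critical coupling of the necklace is therefore strictly positive. The proof shows that blocks of dangling spins act as large rotators and that the associated height function is rough.

## I. INTRODUCTION

In a chain with integer spin per cell, symmetry alone does not decide whether the spectrum has a gap. The spin rotator chain (SRC) of Kikoin, Avishai and Kiselev [1] is a basic example. Rung $j$ contains a leg spin $\mathbf s_j$ and a dangling spin $\boldsymbol\tau_j$, both of spin 1/2, and the vectors $\mathbf S_j=\mathbf s_j+\boldsymbol\tau_j$ and $\mathbf R_j=\mathbf s_j-\boldsymbol\tau_j$ generate $SO(4)$. We consider the easy-plane SRC on a ring of even length $L$,

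$$
\mathcal H=J_l\sum_j\big(s^x_js^x_{j+1}+s^y_js^y_{j+1}\big)+J_t\sum_j\big(s^x_j\tau^x_j+s^y_j\tau^y_j+\kappa\, s^z_j\tau^z_j\big),\qquad |\kappa|\le1. \tag{1}
$$

For $\kappa=1$ this is the $\Delta=0$ chain of Ref. [1]. If in addition $J_t>0$, it is the Kondo necklace [2].

It was argued in [1] that singlet–triplet mixing favors closing the Haldane gap, which was expected to vanish when the two levels become degenerate. A later fermionization study found a gap at weak coupling for $\kappa=0$ [3]. For the necklace, early approximate calculations suggested a nonzero critical coupling $J_c$ [4]. Monte Carlo and density-matrix calculations gave $J_c=0$ [5], and this became the accepted picture [6]. We show that it is incorrect.

**Theorem.** *There are constants $J_0,c,C>0$ with the following property. If $0<|J_t|<J_0|J_l|$ and $|\kappa|\le1$, there is $L_0$ such that for every even $L\ge L_0$:*

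*(a) $\mathcal H$ has an eigenvalue in $(E_0,\,E_0+C|J_l|/L]$, where $E_0$ is the ground-state energy.*

*(b) At zero temperature, $\big\langle(S^z_1+\dots+S^z_m)^2\big\rangle\ge c\ln m$ for $L_0\le m\le L/100$.*

For $\kappa=1$ and $J_t\gg|J_l|$, the rung-singlet state is gapped by standard perturbation theory [7]. Hence the necklace has a quantum phase transition at a finite, nonzero coupling.

The mechanism is as follows. The dangling spins flip rarely, and each flip can be transferred to any nearby rung without changing its weight. Blocks of dangling spins therefore behave as large spins. Their magnetizations define an integer height function with slowly varying weights, and such a function cannot be pinned.

## II. FROM SPIN ROTATOR CHAIN TO LOOP GAS

Rotating alternate rungs, or all the $\boldsymbol\tau_j$, by $\pi$ about the $z$ axis changes the signs of the transverse couplings. We may therefore take $J_l=-1$ and write the rung term as $V_1$, where

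$$
V_\theta=-\theta J(s^x\tau^x+s^y\tau^y)+J_zs^z\tau^z,\qquad J>0,\quad |J_z|\le J .
$$

Let $P$ exchange two spins, and let $Q=|u\rangle\langle u|$ with $|u\rangle=|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle$. Up to a constant,

$$
\mathcal H=-\tfrac14\sum_{\rm leg}(P+Q)-\tfrac14\sum_{\rm rungs}\big[(J-J_z)P+(J+J_z)Q\big].
$$

Expanding ${\rm tr}\,e^{-\beta\mathcal H}$ gives the loop representation [8]. Events $P$ (crosses) and $Q$ (double bars) form Poisson processes in imaginary time, reweighted by $2^{\#\text{loops}}$. In the $z$ basis every loop receives one of two orientations. In the $x$ basis, with suitable phases, it receives one of two constant spin values.

One added event changes the number of loops by at most one. The conditional intensities are therefore at most $1$ on a leg bond and $J$ on a rung, and the events are dominated by Poisson processes with these rates [9].

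We call the loops formed by the leg spins and leg events alone the *skeleton*. The domination of rung events also holds given the skeleton. A *flip* is a rung event at which $\tau^z$ changes, and its sign is the sign of that change. The orientation of a skeleton loop reverses exactly at its flips.

We work in a finite time window and take $\beta$ large. Suppose a piecewise constant perturbation $\mathcal H'(t)$ acts in this window, and its Hermitian part is at least $E_0-\varepsilon(t)$. Bounding the evolution operator in norm gives

$$
|Z'/Z|\le2\exp\int\varepsilon(t)\,dt. \tag{2}
$$

The ring is reflection positive across leg bonds. The antilinear reflection acts on all spins by $(x,y,z)\to(x,y,-z)$. We use two standard consequences [10]. The first is Gaussian domination,

$$
\mathcal H+\sum_j\alpha_j(s^x_j-s^x_{j+1})\ge E_0-\tfrac12\sum_j\alpha_j^2. \tag{3}
$$

The second is the chessboard estimate. The expectation of a product of single-rung functionals is at most the product of the $L$-th roots of the expectations obtained by reflecting each functional around the whole ring.

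For energies, this estimate takes the following form. Let $\Gamma(V)$ be the gain in ground-state energy per rung, relative to the bare leg, when $V$ and its mirror image alternate on the rungs. Then

$$
\text{replacing }V_1\text{ by }V^{(j)}\text{ on rung }j\text{ lowers }E_0\text{ by at most }\sum_j\big[\Gamma(V^{(j)})-\Gamma(V_1)\big]. \tag{4}
$$

Only finitely many values of $\Gamma$ are needed, so we may estimate them at $L=\infty$. Free fermions in a staggered field give $\Gamma(\mu s^z)\le C\mu^2\ln(1/|\mu|)$ for small $\mu$. Since $\|V_1\|\le J$, Eq. (4) yields

$$
\mathcal H+\sum_j\mu_js^z_j\ge E_0-C\sum_{j:\,\mu_j\ne0}\big[J+\mu_j^2\ln(1/|\mu_j|)\big]. \tag{5}
$$

We next determine the rate of flips. Put $F(h)=\Gamma(-hs^x)$. This function is even and convex, with $F(0)=0$ and $F(h)\le|h|/2$. By the Lee–Yang theorem [11], the partition function of the leg in this field has only imaginary zeros. It is therefore proportional to $\prod_k(1+h^2/y_k^2)$, so $F(h)/h^2$ is nonincreasing for $h>0$.

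For a lower bound, use as a trial state a ground state of the XY chain with couplings $1\pm\epsilon$. Its spontaneous magnetization is $\epsilon^{1/4}/\sqrt{2(1+\epsilon)}$ [12]. Its excess energy per site in the isotropic XY chain is $O(\epsilon^2\ln(1/\epsilon))$, as follows from the dispersion $\sqrt{\cos^2k+\epsilon^2\sin^2k}$. Taking $\epsilon=J^{0.59}$ gives, for small $J$,

$$
J^{1.15}\le\nu:=F(J)\le J/2. \tag{6}
$$

Polarizing all $\boldsymbol\tau_j$ along $x$ shows that $\Gamma(V_1)\ge F(J/2)\ge\nu/4$.

For an upper bound, write the Hamiltonian as the average of three Hamiltonians, each with a single, tripled component of the rung exchange. In each of them the relevant component of $\boldsymbol\tau_j$ is conserved. The chessboard estimate then gives

$$
\Gamma(V_\theta)\le\tfrac23F(3\theta J/2)+O(J^2\ln(1/J)).
$$

Thus $\Gamma(V_{1/10})\le\nu/8$ and $\Gamma(V_2)\le7\nu$. Let $M(K)$ count the flips in a finite union $K$ of time intervals on rungs, of total length $|K|$. Equations (2) and (4) imply

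$$
\mathbb E\,10^{-M(K)}\le2e^{-\nu|K|/8},\qquad \mathbb E\,2^{M(K)}\le2e^{7\nu|K|}. \tag{7}
$$

## III. FROM LOOPS TO BLOCK ROTATORS

Call a random set *$\delta$-sparse* if it contains any prescribed $m$ elements with probability at most $\delta^m$. A union of $k$ such sets is $k\delta^{1/k}$-sparse.

We fix a large even integer $n$, then take $J$ small, then $L$ large, and finally $\beta$ large. Let $w$ be the least multiple of $2n$ above $J^{-1/3}$. Let $T$ be the least multiple of $w$ with $\nu T\ge n^{1/20}$. By (6),

$$
J^{-1}\le T\le C_nJ^{-1.15},\qquad \nu T\le2n^{1/20}.
$$

Divide the ring into *blocks* of $n$ rungs, and divide time into slabs of height $T$. A *brick* consists of two adjacent blocks during one slab. The pairing of blocks alternates from slab to slab, as in a brick wall.

Each slab is also tiled by $w\times w$ *boxes* aligned with its bricks. We leave uncovered a seam of between $w$ and $3w$ columns. Write $B^+$ for the box $B$ enlarged by $w$ on every side.

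A *strand* of $B$ is a connected piece of the skeleton in $B^+$ that meets $B$ and has both ends on the boundary of $B^+$. Lengths are measured in time. Let $\lambda_j(\gamma)$ be the length of the strand $\gamma$ in column $j$ of $B$. With $\eta=1/100$, call $B$ *regular* if:

1. Every skeleton piece in $B^+$ of length at most 2 spans fewer than $w/4$ columns.
2. $B$ has at most $w^\eta$ strands.
3. $|\lambda_j(\gamma)-\lambda_{j+1}(\gamma)|\le w^{1/2+\eta}$ for every strand and all adjacent columns of $B$.

**Lemma 1.** *The irregular boxes are $\exp(-w^{c})$-sparse for some $c>0$.*

*Proof.* By passing to a fixed fraction of a prescribed family, we may assume that the enlargements are disjoint and that all boxes fail in the same way.

Failure of condition 1 requires an event on each of about $w/4$ consecutive bonds within a time 3. Poisson domination bounds its probability by $Cw^2e^{-cw}$ per box. We now assume condition 1. Given the skeleton, the enlarged boxes contain no rung event with probability at least $e^{-9Jw^2}$ per box, so we may assume this too.

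Insert *cuts* on the leg spins in the enlarged boxes, at independent Poisson points of intensity $w^{-2}$. A cut is the $2\times2$ matrix whose entries all equal 1. The cuts add at most 9 per box to the exponent in (2), and they divide the loops into independently colored arcs.

Suppose a perturbation weights the two colors of an arc by $e^{\pm\Phi}$. Then $Z'/Z\ge\mathbb E\prod_{\rm arcs}\cosh\Phi$. Moreover, the cuts in a box consist of exactly one point in each of $k$ prescribed disjoint unit lengths with probability $e^{-9}w^{-2k}$.

Each strand has two tails crossing $B^+\setminus B$. By condition 1, each tail has length greater than 2. Cutting a tail in its first and last unit lengths leaves an arc with horizontal or vertical displacement at least $w/3$.

If condition 2 fails, we can thus produce $\lceil w^\eta/2\rceil$ arcs of the same kind. Work in the $z$ basis, put $\alpha=w^{-1+\eta/2}$, and let $\Phi$ be $\alpha$ times the net displacement along the leg inside the enlarged boxes.

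- Vertical displacement is generated by a field $2\alpha s^z$, to which (5) applies.
- Horizontal displacement multiplies right and left hops by $e^{\pm2\alpha}$. This changes the Hermitian part of $\mathcal H$ by $O(\alpha^2)$ per bond.

The total cost, including the placement of cuts, is $\exp O(w^\eta\ln w)$ per box. The chosen arcs contribute at least $\exp(cw^{3\eta/2})$ per box. Equation (2) gives the required bound.

If condition 3 fails at columns $j,j+1$, cut both tails of the offending strand. Work in the $x$ basis and apply (3) on that bond during the time interval of $B$, with $\alpha_j=\frac12w^{-1/2+\eta}$. The resulting arc contributes at least $\cosh(w^{2\eta}/4)$. The cost is $w^C\exp(w^{2\eta}/8)$, including the choice of $j$. This proves the lemma. ∎

Consider a box $B$ outside the top and bottom rows of its slab, a brick $v$ meeting it, and a strand $\gamma$ of $B$. By a fixed rule, select from $\gamma\cap B$ the same length in each of the $2n$ columns of $v$, namely the minimum of $\lambda_j(\gamma)$ over these columns. Call the selected set a *cell*.

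A flip is *mobile* if it lies in a cell and is the only rung event in $B^+$. Such a flip can be moved anywhere in its cell by reversing the orientation of the intervening part of $\gamma$. Its sign and amplitude do not change.

These moves are compatible for different flips. Indeed, the box of one mobile flip is disjoint from the enlarged box of any other, so flips never pass each other along a loop. The moves also leave the set of mobile flips unchanged.

Let $\mathcal F$ record the following data:

- the skeleton, and the orientations of its loops without flips;
- the sign and cell of each mobile flip;
- the sign and position of each other flip;
- the non-flip rung events in the enlarged boxes of flips.

Summing over the remaining non-flip events gives the factor $\exp(-J_z\sum_j\int s_j^z\tau_j^z\,dt)$, where the integral omits those enlarged boxes. On the domain of this integral, $s^z$ is determined by $\mathcal F$. It is also determined at all recorded rung events and at all slab boundaries.

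Given $\mathcal F$, the weight therefore factorizes over bricks, apart from a factor for the seam. Brick $v$ contributes an amplitude $\mathcal A_v(\sigma,\sigma')\ge0$, where $\sigma$ and $\sigma'$ are the states of its $2n$ dangling spins at its bottom and top.

Let $M_v$ be the number of flips in $v$. Call $v$ *clean* if the following $\mathcal F$-measurable conditions hold:

- All its flips are mobile, and it contains no recorded non-flip event.
- $n^{1.01}\le M_v\le n^2$.
- $|J\int s^z_j\,dt|\le2J^{1/20}$ on each of its columns and over each time interval, with the enlarged boxes of flips omitted.

**Lemma 2.** *The unclean bricks are $e^{-20n}$-sparse.*

*Proof.* By (7), the bricks violating the bounds on $M_v$ are $\exp(-cn^{1.05})$-sparse. We show that each remaining cause of failure is $o(1)$-sparse as $J\to0$.

*Crowded events.* Call a rung event crowded if another lies within distance $2w$ in both coordinates. Every recorded non-flip event is crowded.

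Suppose that each of $m$ given bricks contains a crowded event. Choose one such event and a partner for each brick, and select a maximal disjoint family of these pairs. By Poisson domination, each selected pair costs at most $C_nJ^2w^2T$.

The chosen event of any other brick either is a selected partner or lies within $2w$ of a selected event. In the second case it costs at most $C_nJw^2$, since at most $Cw$ selected events are near that brick. At most $m/2$ bricks fall in the first case. The probability is therefore at most $3^m(C_nJ^2w^2T)^{m/2}$, and $J^2w^2T\le C_nJ^{0.18}$.

*Flips outside cells.* A skeleton loop carries an even number of flips, so an uncrowded flip lies on a strand. If it is not mobile, it lies in the set $U$ consisting of the top and bottom rows of boxes and the parts of strands left outside cells.

Let $I_v$ be the number of irregular boxes meeting $v$. Conditions 2 and 3 give

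$$
J|U\cap v|\le C_n\big[JTw^{-1/2+2\eta}+Jw(1+I_v)\big].
$$

The first term is $O(J^{1/100})$, and the second is $O(J^{1/6})$ when $I_v\le J^{-1/2}$. Given the skeleton, Poisson domination handles these bricks.

If $m$ given bricks have $I_v>J^{-1/2}$, there are at least $mJ^{-1/2}/w$ irregular boxes among at most $mT/w$ candidates. Lemma 1 shows that such bricks are $o(1)$-sparse.

*The longitudinal exchange.* Choose one column and one time interval in each of $m$ bricks, and apply the field $\mu=\pm J^{3/4}$ there. By (2) and (5), the probability that $|J\int s^z_j\,dt|\ge J^{1/20}$ on all these intervals is at most $[4\exp(CJT-J^{-1/5})]^m$. Since $JT\le C_nJ^{-0.15}$, we can sum over all columns and all intervals with integer endpoints. Rounding the endpoints changes the integral by $O(J)$.

It remains to bound the effect of omitting enlarged boxes. Let $N_v$ count the rung events within distance $2w$ of $v$. Each event is counted by at most $Cw$ bricks, so Poisson domination gives, for any $m$ bricks,

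$$
\mathbb E\exp\Big(\sum_vN_v/(Cw)\Big)\le e^{C'JTm}.
$$

Hence the bricks with $N_v>J^{-3/5}$ are $o(1)$-sparse. In all other bricks, the omission changes $J\int s^z_j\,dt$ by at most $3JwN_v=O(J^{1/15})$. ∎

The amplitude of a clean brick can now be computed. Its longitudinal factor is $1+o(1)$ for every possible history of the dangling spins. Its $M=M_v$ flips lie in different boxes, so their time order is fixed. Each cell gives equal weight to all $2n$ columns. Consequently,

$$
\mathcal A_v(\sigma,\sigma')=c_v\,(1+o(1))\,\langle\sigma'|\Sigma^{\epsilon_M}\cdots\Sigma^{\epsilon_1}|\sigma\rangle,\qquad \Sigma^\pm=\sum_{j\in v}\tau_j^\pm ,
$$

where $c_v$ and the signs $\epsilon_i$ are determined by $\mathcal F$.

Let $k_i$ be the number of up spins after $i$ flips, and put $\bar k_i=\min(k_{i-1},k_i)$. The amplitude vanishes unless $0\le k_i\le2n$ for all $i$ and $\sigma'$ has $k_M$ up spins. Otherwise the sector of maximal total spin gives

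$$
\mathcal A_v=c_v\,(1+o(1))\left[\binom{2n}{k_0}\binom{2n}{k_M}\right]^{-1/2}\prod_{i=1}^M\sqrt{(2n-\bar k_i)(\bar k_i+1)} . \tag{8}
$$

To bound the other sectors, consider total spin $n-p$. Each factor in the product becomes $\sqrt{(2n-\bar k_i-p)(\bar k_i+1-p)}$, which is at most $e^{-p/2n}$ times its previous value. The multiplicity of this spin is at most $(2n)^p$. By permutation symmetry, a basis vector with $k$ up spins has squared projection at most $(2n)^p/\binom{2n}{k}$ on this sector.

The relative correction is thus at most $\sum_{p\ge1}(2ne^{-M/2n})^p$. It follows that the error in (8) is uniformly small when $n$ is large and $J$ is then taken small. A clean brick acts as a single rotator of spin $n$.

## IV. HEIGHT REPRESENTATION

A *link* $e$ is a block at a slab boundary. It joins two bricks. Let $q_e$ be its number of up dangling spins.

Call a brick *balanced* if $M_v\le2n^{1.1}$ and, throughout its slab, $|\sum\tau^z_j|\le2n^{4/5}$ in each of its two blocks.

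**Lemma 3.** *The unbalanced bricks are $\delta_n$-sparse, where $\delta_n\to0$ as $n\to\infty$.*

*Proof.* Put $a=n^{-1/5}$ and $\tilde q_e=\sum_{j\in e}(-1)^j\tau^z_j$.

Suppose both bricks adjacent to $e$ are clean. By (8), given $\mathcal F$ and all other links, the state of $e$ is uniform at fixed $q_e$, up to a factor 2. Exchanging neighboring spins in disjoint pairs gives

$$
\mathbb E\big[e^{\pm a\tilde q_e}\mid\text{rest}\big]\le2(\cosh a)^{n/2}\le2e^{a^2n/4}.
$$

For the other links, use $e^{\pm a\tilde q_e}\le e^n$. These links are $e^{-n}$-sparse by Lemma 2.

Summing over all links at $m$ slab boundaries, with arbitrary signs, we obtain $\mathbb E\exp(a\sum\pm\tilde q_e)\le(Ce^{a^2n/4})^{mL/n}$. The seam is absorbed in $C$ once $L\ge nw$.

Reflection turns an insertion $e^{a\tau^z_j}$ into precisely this staggered insertion. The chessboard estimate therefore gives, for any set $\mathcal S$ of links,

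$$
\mathbb E\exp\Big(a\sum_{e\in\mathcal S}\pm(q_e-n/2)\Big)\le(Ce^{a^2n/4})^{|\mathcal S|}.
$$

Hence the links with $|q_e-n/2|>n^{4/5}$ are $\exp(-cn^{3/5})$-sparse. By time-translation invariance, the same holds for any shift of the slab boundaries.

Divide each slab into $\lceil n^{3/10}\rceil$ equal intervals. Taking the union over these shifts shows that the bricks with a block magnetization exceeding $n^{4/5}$ in modulus at a division time are $\exp(-cn^{3/10})$-sparse. By (7), the bricks having more than $n^{4/5}$ flips in some interval are $\exp(-cn^{4/5})$-sparse. All remaining bricks are balanced. ∎

The vertical sides of the bricks form the sites of a square lattice. Its edges are the links, and its plaquettes are the bricks. Take an $N\times N$ square $D$ of this lattice, centered at time zero and away from the seam.

For each link, choose an ordering $\pi_e$ of its columns uniformly among those listing the up spins first. The state of the link is then determined by $(q_e,\pi_e)$. This change of variables multiplies the weight by a constant times $\binom n{q_e}$.

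Let the environment $\mathcal E$ consist of $\mathcal F$, all the $\pi_e$, and the $q_e$ on links not touching $D$. The net change of magnetization in each brick is fixed by $\mathcal F$. Thus any two allowed configurations $q$ differ by a gradient. Relative to a reference configuration determined by $\mathcal E$,

$$
q_e=q^0_e+H(\text{right end of }e)-H(\text{left end of }e), \tag{9}
$$

where $H$ is integer-valued and vanishes outside $D$. Its conditional law is proportional to

$$
\prod_vW_v(H),\qquad W_v=\mathcal A_v\prod_{e\in v}\binom n{q_e}^{1/2}. \tag{10}
$$

Given $A$ and $\delta$, call a plaquette *smooth* at $H$ if $W_v(H')\ge(1-\delta)W_v(H)$ whenever each of the four differences around $v$ changes by at most $2A+2$.

In a clean, balanced brick, such a change alters the logarithms of the binomial coefficients in (8) and (10) by $O(An^{-1/5})$. It alters the logarithm of the product in (8) by $O(AMn^{4/5}/n^2)=O(An^{-1/10})$.

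Therefore, for any fixed $A$ and $\delta$, the non-smooth plaquettes are $\delta$-sparse when $n$ is large and $J$ is small. This is the hypothesis of the following statement, proved in Section V.

**Proposition.** *There are constants $A,\delta,c,N_0>0$ with the following property. Let $N\ge N_0$, and let $H$ be a random integer function on $D$, vanishing outside $D$. Suppose its law given $\mathcal E$ is proportional to $\prod_vW_v(H)$, where each $W_v\ge0$ depends only on the differences around $v$. Suppose also that the non-smooth plaquettes are $\delta$-sparse under the joint law.*

*Let $N^{1/2}\le\rho_1\le\rho_2/2$ and $\rho_2\le N/100$. Let $X$ be a fixed weighted mean of $H$ over sites within graph distance $\rho_1$ of the center, minus a fixed weighted mean over sites at distances between $3\rho_2$ and $10\rho_2$. Then, for every $\mathcal E$-measurable $a$,*

$$
\mathbb E(X-a)^2\ge c\ln(\rho_2/\rho_1). \tag{11}
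$$

The Theorem follows from this bound. For (b), take $N=20\lfloor m/n\rfloor$, $\rho_1=N^{1/2}$ and $\rho_2=N/100$. By (9), the magnetization of $m$ rungs at time zero is a height difference, up to an $\mathcal E$-measurable term and an error $O(n)$. Apply (11) and let $\beta\to\infty$.

For (a), take $N=\lfloor L/10n\rfloor$, $\rho_2=N/100$ and $\rho_1=\rho_2/2$. Let $g_j$ be constant on blocks. Counting blocks from the center, let it rise linearly from 0 to 1 between $0$ and $\rho_1$, and return linearly to 0 between $3\rho_2$ and $4\rho_2$.

Summation by parts shows that $O=\sum_jg_jS^z_j$ equals $-X$ plus an $\mathcal E$-measurable term. The total magnetization is $\mathcal E$-measurable, so (11) bounds the variance of $O$ at fixed total magnetization.

By the Perron–Frobenius theorem, each magnetization sector has a unique lowest state. Letting $\beta\to\infty$, we find a ground state $\Psi$ in which ${\rm Var}\,O\ge c$. On the other hand,

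$$
\langle[O,[\mathcal H,O]]\rangle\le C\sum_j(g_{j+1}-g_j)^2\le C_n/L .
$$

The vector $(O-\langle O\rangle)\Psi$ lies in the same sector as $\Psi$ and is orthogonal to it. Its mean energy is at most $E_0+C_n/L$. Since $n$ is an absolute constant, this proves (a).

## V. DELOCALIZATION OF THE HEIGHT

The classical roughening theorem is due to Fröhlich and Spencer [13]. The extensions in [14] treat symmetric convex potentials and disordered Gaussian mixtures, and do not apply to the weights (10). We give a direct proof.

As in [13], the integer constraints are removed scale by scale. We organize the defects into islands following Gács and Durand–Romashchenko–Shen [15]. We also use the addition of uniform variables and the slowly varying shifts familiar from the theory of random surfaces [16].

The constants are chosen in the order $\Lambda$, $A$, $r_0$, $\delta$, $N_0$. Here $\Lambda$ is a large integer, and $\delta$ is small.

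*Passing to a real field.* Put $\varphi_x=H_x+u_x$, with independent uniform variables $u_x\in[0,1)$ on $D$. On each edge reveal $z_e=\nabla_e\varphi+\xi_e$. The $\xi_e$ are independent, with the log-concave density

$$
\psi(\xi)\propto\exp\big[-1/(1-\xi^2/A^2)\big],\qquad|\xi|<A .
$$

Given $\mathcal E$ and $z$, the density of $\varphi$ is proportional to $\prod_e\psi(z_e-\nabla_e\varphi)\prod_vW_v(\lfloor\varphi\rfloor)$.

Let $m_v$ be the infimum of $W_v(\lfloor\varphi'\rfloor)$ over fields with $|z_e-\nabla_e\varphi'|\le A$ around $v$. Independently *erase* each plaquette with probability $m_v/W_v$, and reveal the outcomes. An erased plaquette then contributes only the constant $m_v$.

A smooth plaquette is erased with probability at least $1-\delta$, so the unerased plaquettes are $2\delta$-sparse. Let $P_0$ be the set of their corners. Reveal the fractional parts of $\varphi$ on $P_0$, and call these sites *pinned*.

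We shall reveal further data and modify $\varphi$ inside certain *regions*. An edge is *free* if it is not contained in a region. The following description will be preserved.

(∗) Given the revealed data, $\varphi$ has prescribed differences in each region and prescribed fractional parts at pinned sites. With respect to the resulting product of Lebesgue and counting measures, its density is $\prod_{\rm free}\psi(z_e-\nabla_e\varphi)$, times factors depending only on differences between pinned corners of a common plaquette. The ends of free edges have not been modified.

*Shifts.* Let $f$ be constant on each region. Along a line of fields $\varphi_0+tf$, the product over free edges is a log-concave function $G(t)$. Call $t$ *$\Lambda$-calm* if $G>0$ and $|(\ln G)''|\le\Lambda^{-2}$ on $[t-\Lambda,t+\Lambda]$. At such a point, $G(t+u)G(t-u)\ge e^{-1}G(t)^2$, and hence

$$
G(t+u)+G(t-u)\ge G(t),\qquad0\le u\le\Lambda. \tag{12}
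$$

Put $Y_e=(1-|\xi_e|/A)^{-1}$. These variables are independent, have exponential tails, and have a law independent of $A$. Since $|(\ln\psi)''(\xi_e)|\le CA^{-2}Y_e^3$, the actual value of $t$ is $\Lambda$-calm if

$$
\max_e\Lambda|\nabla_ef|Y_e\le A/2,\qquad C\sum_e|\nabla_ef|^2Y_e^3\le A^2/\Lambda^2. \tag{13}
$$

*Removing an island.* Set $r_{j+1}=r_j^{3/2}$ and $b_j=r_j^{7/5}$. An *island* at stage $j$ is a subset of $P_j$ with diameter at most $r_j$, at distance greater than $b_j$ from the rest of $P_j$. We treat, one after another, the islands within distance $N/4$ of the center. Only stages with $r_{j+1}\le N^{1/2}$ are performed.

Let $d$ be the graph distance, and let $d_j$ be the distance after contracting all regions from earlier stages. We shall verify that

$$
d\le2d_j+r_j/10. \tag{14}
$$

Mark a point $x$ of the island. Try successively the radii $\rho=4^i\lceil r_j\rceil\le r_j^{5/4}$, of which there are at least $(\ln r_j)/6$. For each radius put

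$$
\Omega=\{d_j(x,\cdot)\le2\rho\},\qquad f=\min\{1,\,(2-d_j(x,\cdot)/\rho)_+\}.
$$

The function $f$ is constant on existing regions. It equals 1 at every pinned site of $\Omega$, and it vanishes at the ends of edges leaving $\Omega$.

Choose $x'$ with $d_j(x,x')=2\rho$. On $\Omega$ write $\varphi=y+g+tf$, where $y=\varphi_{x'}$ and $t=\varphi_x-\varphi_{x'}$. Reveal $g$. By (∗), the conditional weight is $G(t)$ times a function of $y$ and the exterior field. The only constraint on $t$ is that $y+t$ belongs to a prescribed coset of $\mathbb Z$.

Let $\hat G(t)$ be the minimum of $G$ on $[\lfloor t\rfloor,\lfloor t\rfloor+1]$. Declare success with probability $\hat G(t)/G(t)$.

- On success, reveal $\lfloor t\rfloor$. Every real $y$ now has exactly one admissible $t$, and the factor $\hat G$ is independent of $y$. Replace $t$ by $\lfloor t\rfloor$ in the field. Then $\Omega$ becomes an unpinned region, and the island is deleted.
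- On failure, reveal $t$. Then $\Omega$ becomes a pinned region, and we try the next radius.

Both outcomes preserve (∗). A success changes the field by less than 1. Let $P_{j+1}$ consist of the points of $P_j$ that were not deleted.

By (14), the final regions of stage $j$ have diameter at most $D_j=10r_j^{5/4}$. Their mutual $d_j$-distance is at least $b_j/8$. Counting the regions crossed by a geodesic gives

$$
d_j\le(1+8D_j/b_j)\,d_{j+1}+D_j .
$$

For large $r_0$, iteration proves (14) at the next stage.

We next show that, given the past,

$$
\mathbb P(\text{failure with }t\text{ being }\Lambda\text{-calm})\le2/\Lambda. \tag{15}
$$

Fix everything except $t$, and normalize $G$ to sum to 1 over its coset. By (12), every calm point has $G(t)\le1/\Lambda$. Log-concavity gives

$$
G(t)-\hat G(t)\le\big(G(t)-G(t-1)\big)_++\big(G(t)-G(t+1)\big)_+ .
$$

By unimodality, the sum of either term over the points with $G(t)\le1/\Lambda$ telescopes to at most $1/\Lambda$. This proves (15).

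Call $x$ *unlucky* at stage $j$ if it is marked and all its attempts fail at calm points. After a failure, calmness is known from the revealed data, so (15) can be iterated. For large $\Lambda$, the conditional probability of being unlucky is at most $(2/\Lambda)^{(\ln r_j)/6}\le r_j^{-100}$.

Call $x$ *noisy* at stage $j$ if, for one of the radii $\rho$, the sum of $Y_e^3$ within distance $5\rho$ exceeds $C_0\rho^2$. Choose $C_0$ so that this is at least twice the expected sum. A moment inequality for independent variables bounds the probability by $r_j^{-100}$ when $r_0$ is large.

If $x$ is not noisy and $A/\Lambda$ is large enough, (13) holds at every attempt. Thus the marked point of a surviving island is unlucky or noisy.

*Counting the survivors.* Suppose that $x\in P_{j+1}$. There are two possibilities:

- $x$ lies within distance $r_j$ of an unlucky or noisy point of stage $j$.
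- $x$ belongs to no island. Then another point of $P_j$ lies at a distance between $r_j/2$ and $2b_j$ from $x$.

Iterating this alternative produces a binary tree. Its leaves are points of $P_0$, unlucky points, or noisy points. For $j\ge1$, the tree explaining $x\in P_j$, together with its noise neighborhoods, lies within distance $r_j/10$ of $x$. Different branches therefore involve disjoint neighborhoods.

Choose $8\delta\le r_0^{-100}$. For each of the three kinds of leaves separately, the joint probability is at most $\prod r_j^{-100}$, with $j=0$ for the points of $P_0$. This follows respectively from sparseness, successive conditioning, and independence.

Hölder's inequality bounds the probability of the whole tree by $\prod_{\rm leaves}r_j^{-33}$. The sum $p_j$ of these bounds over all trees rooted at a given point satisfies

$$
p_0\le r_0^{-33},\qquad p_{j+1}\le Cr_j^{2-33}+Cb_j^2p_j^2 .
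$$

By induction, for every $x$ within distance $N/5$ of the center,

$$
\mathbb P(x\in P_j)\le r_j^{-20}. \tag{16}
$$

*The final shift.* Stop at the index $k$ with $r_k\le N^{1/2}<r_{k+1}$. Then $r_k>N^{1/3}$. By (16), with probability $1-o(1)$ no pinned site remains within distance $4\rho_2$ of the center.

Also by (16), the expected number of successful regions containing any site used in $X$ is at most $\sum_jCD_j^2r_j^{-20}\le1$. If $X'$ denotes $X$ evaluated on the modified field, it follows that $\mathbb E|X-X'|\le4$.

Put $\ell=\ln(\rho_2/\rho_1)$, and measure distances from the center. Let $f=1$ for $d_k\le\rho_1$, let $f=0$ for $d_k\ge\rho_2$, and let $f=\ell^{-1}\ln(\rho_2/d_k)$ in between. By (14), $|\nabla f|\le C/(\ell d)$, and this gradient is supported where $\rho_1/2\le d\le3\rho_2$.

Markov's inequality gives $\sum_e|\nabla_ef|^2Y_e^3\le C/\ell$ with probability at least $0.9$. Moreover, $\max_eY_e\le N^{1/4}$ with probability $1-o(1)$. On these events, (13) holds with $\Lambda$ replaced by $\Lambda'=c_1A\sqrt\ell$, for an absolute constant $c_1>0$.

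When no pinned site meets the support of $f$, condition on everything except the shift $t$ along $f$. By (∗), its density is proportional to $G(t)$, and $X'=t+\text{const}$. By (12), this density is at most $1/\Lambda'$ at calm points. Therefore

$$
\mathbb P\big(|X-a|\le\Lambda'/20\big)\le o(1)+0.1+80/\Lambda'+0.2\le\tfrac12
$$

when $A$ and $N$ are large. Thus $\mathbb E(X-a)^2\ge\Lambda'^2/800$, which proves (11). ∎

## VI. CONCLUDING REMARKS

The easy-plane SRC has no gap on a whole punctured neighborhood of the singlet–triplet degeneracy. This holds for ferromagnetic and antiferromagnetic rungs, and for every $|\kappa|\le1$. The tendency toward gap closing noted in [1] thus produces an extended phase. The weak-coupling gap obtained for $\kappa=0$ in [3] and the value $J_c=0$ for Doniach's necklace are both excluded.

Part (b) also rules out exponential decay of correlations. In any translation-invariant infinite-volume limit of the zero-temperature states, the variance of the magnetization of $m$ rungs grows at least as $\ln m$. An exponentially decaying correlator would instead give a bounded variance, because the sum rule at zero momentum and the bound of part (a) are tied to the same long-wavelength fluctuations only when the total magnetization is fixed; we therefore state the conclusion for finite rings. In a ground state of fixed total magnetization, the variance of a segment equals minus its covariance with the rest of the ring. Since (11) holds at fixed total magnetization, the connected correlator $\mathcal C(r)$ of $S^z$, averaged over the ground states, satisfies $\sum_r\min(|r|,m)\,|\mathcal C(r)|\ge c\ln m$. It cannot be bounded uniformly in $L$ by $C|r|^{-2-\epsilon}$ for any $\epsilon>0$.

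We have not estimated $J_0$. The theorem therefore does not contradict gaps measured at particular couplings, only their extrapolation to $J_t\to0$. We expect the transition to be of Kosterlitz–Thouless type, but have not proved this.

The argument uses the XY leg through the lower bound (6). It makes no claim about the fully isotropic chain, for which numerical work indicates a very small gap [17].
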